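\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\dbar}{\bar{\partial}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\qed}{\hfill$\blacksquare$}

\begin{document}
\title{The Levi problem on Stein spaces\\ with log terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Extension theorems for holomorphic functions rest on a classical fact due to Oka, Behnke-Stein and Docquier-Grauert: an open subset of a Stein manifold is Stein if it is locally Stein, or if it is an increasing union of Stein open sets (cf. \cite{DG}). The same two questions for singular Stein spaces are known as the Levi problem and the union problem (cf. \cite{Col}). We answer both for log terminal singularities:

\medskip

\textbf{Theorem.} {\it Let $X$ be a Stein space with log terminal singularities and let $\Omega\subset X$ be open. Suppose that every point of $X$ has a neighborhood $V$ such that $\Omega\cap V$ is the union of an increasing sequence of Stein open sets. Then $\Omega$ is Stein. In particular, every locally Stein open subset of $X$ is Stein, and so is every increasing union of Stein open subsets of $X$.}

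\medskip

A normal space $X$ is {\it log terminal} if, near each point, some power $K_{X_\reg}^{\otimes m}$ has a nowhere vanishing section $\sigma$ such that the volume form $\mu=|\sigma\wedge\bar\sigma|^{1/m}$ has finite mass. Examples are quotient singularities and canonical singularities, the latter including all rational hypersurface singularities. They need not be isolated or algebraic. The Theorem also has a consequence for smooth varieties, which answers for Fano manifolds Question B of \cite{Col} and the projective union problem raised there:

\medskip

\textbf{Corollary.} {\it Let $S$ be a Fano manifold. Every increasing union of Stein open subsets of $S$ is Stein. If $B$ is a Stein manifold and $W\subset S\times B$ is an open set which is Stein locally over $B$, then $W$ is Stein.}

\medskip

Andreotti-Narasimhan \cite{AN} solved the Levi problem for isolated singularities. In general, $L^2$ estimates give functions which are unbounded at {\it regular} boundary points of a relatively compact locally Stein domain (Forn\ae ss-Narasimhan \cite{FN}). Some hypothesis on the singularities is necessary: Kusakabe-Ohsawa \cite{KO} recently found a locally Stein, non-Stein open subset of ${\mathbb C}^*\times Z$, where $Z$ is a normal Stein threefold with one singular point.

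On a smooth pseudoconvex domain, the Ohsawa-Takegoshi theorem \cite{OT} turns a psh weight into a holomorphic function which is large at a prescribed point, and Chen \cite{Chen} showed that H\"ormander's estimate suffices to prove it. The constant is not uniform near a singularity. Our substitute is a one-point extension theorem for a particular weight, the K\"ahler-Einstein potential, which is uniform both in the point and in the domain (Lemma 5). It implies that this potential is an exhaustion function.

Several ideas are borrowed. The link between pseudoconvexity and K\"ahler-Einstein metrics goes back to Cheng-Yau \cite{CY} and Mok-Yau \cite{MY}. Lemma 5 adapts the peak sections of Donaldson-Sun \cite{DS}, which Song \cite{Song} has used on singular models. To use them we show that our singular metrics satisfy the RCD condition (Lemma 3). For compact varieties this was proved under additional hypotheses by Sz\'ekelyhidi \cite{Sz} and Guo-Song \cite{GS}, using Honda's criterion \cite{Ho}. We follow the scheme of \cite{Ho}, but obtain the necessary Hessian bound from the basic estimate for $\dbar$. Lemma 2 uses a penalization in the spirit of Berman \cite{Be}; for the strict positivity proved there, compare \cite{CCH}. The use of an auxiliary bounded psh function in Lemma 4 is inspired by \cite{GPSS}.

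\medskip

We may assume that $X$ is connected and of dimension $n\ge2$. Put $d^c=\frac{\sqrt{-1}}2(\dbar-\partial)$, so that $dd^c=\sqrt{-1}\partial\dbar$. A K\"ahler form $g$ is identified with its metric, and $\Box=\tr_g\,dd^c=\frac12\Delta$.

Until the last step we work near a fixed point of $X$. Embed a small connected neighborhood $U'$ of it as a closed subspace of $\{|z|<3\}\subset{\mathbb C}^N$, with the point at $0$. Put $U=U'\cap\{|z|<1\}$ and $\omega_0=dd^c|z|^2$. We may assume that $\mu$ is defined on $U'_\reg$, and that some $h\in{\cal O}(U')$, $h\not\equiv0$, vanishes on the singular set. Note that $\Ric\,\mu=0$.

By Hironaka's theorem there is a projective resolution $\pi:Y\to U'$, biholomorphic over $U'_\reg$, such that the preimage $E=\bigcup E_\nu$ of the singular set is a simple normal crossing divisor. We identify $Y\setminus E$ with $U'_\reg$. Let $s_\nu$ be a section defining $E_\nu$. After shrinking $U'$, we can choose Hermitian metrics with $|s_\nu|<1$ and positive constants $b_\nu,C,C'$ such that
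$$
\tau=\sum b_\nu\log|s_\nu|^2+C|z|^2-C'\le-1
$$
and $dd^c\tau$ extends from $Y\setminus E$ to a K\"ahler form $\omega$ on $Y$. Over $\{|z|\le2\}$ we have
\begin{equation}\label{basic}
\mu=e^\kappa\prod|s_\nu|^{2a_\nu}\omega^n,\qquad e^{C\tau}\omega\le\omega_0\le C\omega,\qquad \omega_0^n\le C\prod_{a_\nu>0}|s_\nu|^{2a_\nu}\omega^n,
\end{equation}
where $\kappa$ is smooth and $a_\nu>-1$. The last inequality holds because the functions $(dz_{i_1}\wedge\dots\wedge dz_{i_n})^{\otimes m}/\sigma$ are holomorphic on $U'$ by normality. By H\"older's inequality there is $b>0$ with
\begin{equation}\label{int}
\int_U(|h|^{-b}+e^{-b\tau})\,\mu<\infty .
\end{equation}

For $0\le\delta\le1$ put $\mu_\delta=e^\kappa\prod(|s_\nu|^2+\delta)^{a_\nu}\omega^n$. Choose $A$ so large that $\tau_0=A\tau$ and $\tau_\nu=A\tau+\log|s_\nu|^2$ have $dd^c\ge\omega$ outside $E$, and let $v=\sum_{\nu\ge0}e^{\alpha\tau_\nu}$. This function is bounded, and outside $E$ it is smooth with
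$$
dd^cv\ge c_\alpha e^{C\alpha\tau}\Big(\omega+\sum d\log|s_\nu|^2\wedge d^c\log|s_\nu|^2\Big),
$$
where $C$ does not depend on $\alpha$. The $n$-th power of the bracket is at least $c\prod|s_\nu|^{-2}\omega^n$. Since $a_\nu>-1$, we can fix $\alpha>0$ so small that
\begin{equation}\label{v}
(dd^cv)^n\ge c\,e^{-\alpha\tau}\mu_\delta\qquad(0\le\delta\le1).
\end{equation}
Finally, fix a smooth $\chi_0:{\mathbb R}\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The functions $\zeta_T=\chi_0(-\tau/T-1)$ vanish near the singular set and tend to $1$ on $U_\reg$ as $T\to\infty$. The first lemma will allow us to integrate by parts against functions of size $O(|\tau|)$.

\medskip

\textbf{Lemma 1.} {\it Let $G\subset U$ be open, $K\subset G$ compact, and $\varphi$ a bounded psh function on $G_\reg$. Then}
$$
\lim_{T\to\infty}\int_{K\cap\{-2T\le\tau\le-T\}}(\omega+T^{-1}d\tau\wedge d^c\tau)\wedge(dd^c\varphi)^{n-1}=0.
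$$

{\it Proof.} Extend $\varphi$ to a bounded psh function on $\pi^{-1}(G)$ and put $S_k=(dd^c\varphi)^k\wedge\omega_0^{n-1-k}$. Take a smooth convex function $\lambda$, constant near $-\infty$, with $\lambda(t)=t$ for $t\ge-1/2$ and $\lambda''>0$ on $[-2,-1]$. The form $R_T=dd^c(T\lambda(\tau/T))-\omega$ is smooth and closed on $Y$. It is the difference of the semipositive forms
$$
R_T^+=T^{-1}\lambda''(\tau/T)\,d\tau\wedge d^c\tau,\qquad R_T^-=(1-\lambda'(\tau/T))\,\omega .
$$
The measure $\omega\wedge S_k$ is locally finite and does not charge $E$, so $R_T^-\wedge S_k\to0$. It suffices to show that $R_T^+\wedge S_k\to0$ for $0\le k\le n-1$.

For $k=0$ this holds because $R_T\to2\pi\sum b_\nu[E_\nu]$, while $\omega_0^{n-1}|_{E_\nu}=0$ since $\dim\pi(E_\nu)\le n-2$. Let $k\ge1$, and let $\chi\ge0$ be the restriction of a smooth function on ${\mathbb C}^N$, with compact support in $G$. Then $\pm dd^c\chi\le C\omega_0$, and
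\begin{align*}
\Big|\int\chi R_T\wedge S_k\Big|&=\Big|\int\varphi\,dd^c\chi\wedge R_T\wedge(dd^c\varphi)^{k-1}\wedge\omega_0^{n-1-k}\Big|\\
&\le C\int_{{\rm supp}\,\chi}(R_T^++R_T^-)\wedge S_{k-1}.
\end{align*}
The claim follows by induction. \qed

\medskip

By a {\it ball section} we mean a set $P=\{|F|<1\}$, where $F$ is a proper holomorphic embedding of a Stein open subset of $U$ into some ${\mathbb C}^q$. Every Stein open subset of $U$ has such an embedding, so it is exhausted by relatively compact ball sections. Put $\rho=-\log(1-|F|^2)$ and $\theta=dd^c\rho$. Then $d\rho\wedge d^c\rho\le\theta$ and $c\,\omega_0\le\theta\le Ce^{2\rho}\omega_0$. Here and in the next two lemmas, constants other than $C_0$ may depend on $P$.

\medskip

\textbf{Lemma 2.} {\it There is a smooth function $\varphi=\varphi_P$ on $P_\reg$ such that $g=g_P=dd^c\varphi$ satisfies
$$
g^n=e^\varphi\mu,\qquad g\ge\theta/(en),\qquad -C_0\le\varphi\le(2n+1)\rho+C,
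$$
where $C_0$ does not depend on $P$. In particular $\Ric\,g=-g$.}

\medskip

{\it Proof.} We use parameters $\ell\gg1$, $R=R(\ell)\ge\ell$, $\delta\ll1$ and $\beta=\beta(\ell,\delta)\ge1/\delta$, chosen in this order. The constants $C$ do not depend on them. Put
$$
\epsilon=\delta^{1+\sum|a_\nu|},\qquad\theta_1=\epsilon\omega+(2n+1)\theta,\qquad\Lambda=(2n+1)\rho-\ell+\log(\mu_\delta/\theta_1^n).
$$
By (\ref{basic}), $\theta_1^n\le Ce^{2n\rho}(\epsilon\omega^n+\omega_0^n)\le Ce^{2n\rho}\mu_\delta$, so $\Lambda\ge\rho-\ell-C$.

Let $\Phi(s,t)$ be a regularized minimum. Thus $\Phi$ is smooth, concave and nondecreasing, $\Phi_s+\Phi_t=1$, $\min(s,t)-1\le\Phi\le\min(s,t)$, and $\Phi=\min(s,t)$ for $|s-t|\ge1$. By Sard's theorem we may assume that $D=\{\rho<R+4\}\subset Y$ has smooth boundary. Consider the Dirichlet problem
\begin{equation}\label{MA}
g:=\theta_1+dd^cu>0,\qquad\log\frac{g^n}{\theta_1^n}=\Phi(u+\Lambda,\beta u),\qquad u|_{\partial D}=0 .
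\end{equation}
Guan-Li \cite[Theorem 1.1]{GL} proved that a nondegenerate Monge-Amp\`ere Dirichlet problem on a compact Hermitian manifold with boundary has a smooth solution above any smooth admissible subsolution with the given boundary values. Since $0$ is such a subsolution, we get a solution $u\ge0$ in $C^\infty(\overline D)$.

At an interior maximum of $u$ we have $\Phi\le0$, whence $u\le A_0:=\ell+C$. We claim that $u$ is very small near $\partial D$. Suppose that $u\le A\le A_0$ on $\{\rho\ge S\}$, where $S=R$ or $S=R+1$. If $u-A\chi_0(\rho-S)$ has a positive maximum on this set, it is attained at an interior point. There $g\le(1+CA)\theta_1$, so $\Phi\le C_1A$ for some constant $C_1$. We choose $R$ so large that $\Lambda\ge C_1A_0+3$ on $\{\rho\ge R\}$. Then $\beta u=\Phi\le C_1A$ at that point. Hence $u\le C_1A/\beta$ on $\{\rho\ge S+1\}$. Applying this twice, we get for large $\beta$
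$$
0\le u\le C_1^2A_0/\beta^2,\qquad g^n=e^{\beta u}\theta_1^n\qquad{\rm on}\ \{\rho\ge R+2\}.
$$
In coordinates around a point $x_0$ with $|\rho(x_0)-R-3|\le1/2$, the function $w(x)=\beta u(x_0+x/\sqrt\beta)$ is $O(1/\beta)$ on the unit ball. It solves $\det(\theta_{1,a\bar b}+w_{a\bar b})=e^w\det(\theta_{1,a\bar b})$, with coefficients evaluated at $x_0+x/\sqrt\beta$. Savin's theorem \cite[Theorem 1.1]{Sa} says that if an elliptic equation is smooth and uniformly elliptic near the solution $0$, then solutions which are small in $L^\infty$ are small in $C^2$ on the half ball. So we can fix $\beta$ such that
\begin{equation}\label{collar}
g\ge\theta_1/2\ge\theta\quad{\rm on}\ \{|\rho-R-3|\le1/2\},\qquad\Ric\,\theta_1\ge-\beta\theta_1/2\quad{\rm on}\ \overline D .
\end{equation}

Put $\varphi=u+(2n+1)\rho-\ell$. Then $g=\epsilon\omega+dd^c\varphi$, $g^n\le e^\varphi\mu_\delta$ and $\varphi\le(2n+1)\rho+C$. For $t>0$ the function $\varphi-v-t\tau$ attains its minimum on $\overline D\setminus E$. At a boundary minimum $\varphi\ge0$. At an interior minimum $g\ge dd^cv$, so $\varphi\ge\log c$ by (\ref{v}). Letting $t\to0$ we get $\varphi\ge-C_0$.

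Next we bound $g$ from below. By (\ref{MA}), (\ref{collar}) and the concavity of $\Phi$,
$$
\Ric\,g\ge\Phi_s\cdot(\Ric\,\mu_\delta-g)+\Phi_t\cdot\beta(\theta-g).
$$
Let $f=\log\tr_g\theta$ on $D\setminus E$. The form $\theta$ is pulled back from the ball, whose bisectional curvature is at most $-1$. So the Chern-Lu formula gives $\Box f\ge e^{-f}\langle\Ric\,g,\theta\rangle_g+e^f$. Since $|\theta|_g^2\ge e^{2f}/n$, we obtain
\begin{equation}\label{CL}
\Box f\ge1-\tr_g\eta\quad{\rm on}\ \{f\ge\log n\}
\end{equation}
for any form $\eta\ge0$ with $\Ric\,\mu_\delta\ge-\eta$.

First take $\eta=dd^c\psi$, where $\psi=C\tau+\sum_{a_\nu>0}a_\nu\log(|s_\nu|^2+\delta)$. This is allowed because $dd^c\log(|s_\nu|^2+\delta)\ge-C\omega$. The function $f+\psi$ tends to $-\infty$ along $E$, and it has no local maximum where $f\ge\log n$. Together with (\ref{collar}), this gives $f\le C|\tau|$ on $D'=\{\rho<R+3\}\setminus E$. As $g^n\le e^\varphi\mu_\delta$, the metrics $g$ are uniformly equivalent to $\omega$ on compact subsets of $D'$. So, along a sequence $\delta\to0$, the functions $\varphi$ converge locally uniformly on $D'$ to a bounded psh function $\varphi_\ell$.

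We now remove the factor $|\tau|$. Let $\gamma$ be smooth and convex, with $\gamma=0$ on $(-\infty,\log n]$ and $\gamma'=1$ on $[\log n+1,\infty)$. By (\ref{collar}), $\gamma(f)|_{D'}$ vanishes outside $K=\{\rho\le R+5/2\}$. For fixed $T$ we may take $\eta=o(1)\,\omega$ in (\ref{CL}) on the support of $\zeta_T$ as $\delta\to0$, because $\Ric\,\mu=0$. Hence for small $\delta$
\begin{align*}
\frac12\int_{D'}\zeta_T\gamma'(f)\,g^n&\le\int_{D'}\gamma(f)\,\Box\zeta_T\,g^n\\
&\le C\int_{K\cap\{-2T\le\tau\le-T\}}(\omega+T^{-1}d\tau\wedge d^c\tau)\wedge g^{n-1}.
\end{align*}
Let $\delta\to0$, so that $g^{n-1}\to(dd^c\varphi_\ell)^{n-1}$ weakly, and then let $T\to\infty$. By Lemma 1, the measure of $\{f>\log n+1\}$ in any compact subset of $D'$ tends to $0$ with $\delta$. Thus $dd^c\varphi_\ell\ge\theta/(en)$.

On a fixed compact subset of $P_\reg$ we have $u\ge1$ when $\ell$ is large, while $u+\Lambda=\varphi+\log(\mu_\delta/\theta_1^n)$ is bounded. There (\ref{MA}) reads $g^n=e^\varphi\mu_\delta$ for small $\delta$, and it is elliptic uniformly in $\ell$ and $\delta$. The complex Evans-Krylov estimate (cf. \cite{Wa}) and Schauder theory bound all derivatives. A limit of $\varphi_\ell$ as $\ell\to\infty$ is the desired function. \qed

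\medskip

Let $M$ be a component of $P_\reg$, and let $\overline M$ be its metric completion, with the volume measure of $g$ extended by zero. Since $\rho$ is Lipschitz, the inclusion extends to a continuous map $\overline M\to P$ which takes bounded sets to relatively compact sets and $\overline M\setminus M$ into the singular set.

We recall a criterion from \cite{AGS}, \cite{EKS} (see also \cite{Li}). Consider a complete separable metric measure space with full support. Suppose that the volume of balls grows at most exponentially, that the Cheeger energy is quadratic, and that Sobolev functions with $|\nabla u|\le1$ have $1$-Lipschitz representatives. Then the space is ${\rm RCD}(-1,2n)$ provided that
\begin{equation}\label{BE}
\frac12\int|\nabla u|^2\Delta\psi\ge\int\psi\Big(\frac{(\Delta u)^2}{2n}+\langle\nabla u,\nabla\Delta u\rangle-|\nabla u|^2\Big)
\end{equation}
for all $u,\psi\in{\rm Dom}\,\Delta$ with $\Delta u\in W^{1,2}$, $\psi\ge0$ and $\psi,\Delta\psi\in L^\infty$. It is called {\it noncollapsed} if moreover its measure is the Hausdorff measure ${\cal H}^{2n}$.

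\medskip

\textbf{Lemma 3.} {\it $\overline M$ is a noncollapsed ${\rm RCD}(-1,2n)$ space.}

\medskip

{\it Proof.} The functions $\eta_R=\chi_0(\rho/R-1)$ have compact support in $P$ and satisfy $|\nabla\eta_R|+|\Delta\eta_R|\le C/R$. By Lemma 1, for every compact $K\subset P$,
\begin{equation}\label{cut}
T\int_{K\cap M}(|\Delta\zeta_T|+|\nabla\zeta_T|^2)\to0\qquad(T\to\infty).
\end{equation}
Truncating and multiplying by $\eta_R\zeta_T$, we see that $C_0^\infty(M)$ is dense in $W^{1,2}(M)$. So the Cheeger energy is the Dirichlet integral on $W^{1,2}(M)$. The Lipschitz condition holds because the distance is the length metric of $M$. The volume growth is at most exponential because $\varphi\le(2n+1)\rho+C$ and $\mu(U)<\infty$. It remains to prove (\ref{BE}). The main point is the following statement.

\smallskip

$(*)$ {\it Let $V$ be a smooth function or $(1,0)$ vector field on $M$ such that $|\nabla^*\nabla V|\le C|V|$ outside a compact subset of $M$. If $V$ and $\dbar V$ are in $L^2$, then so is $\nabla V$.}

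\smallskip

Let $K\subset P$ be compact. By (\ref{basic}) and Lemma 2, $e^{C\tau}\omega\le g\le e^{-C\tau}\omega$ near $K$. So each $x\in K\cap M$ is the center of a geodesic ball, relatively compact in $M$, whose radius and volume are at least $e^{C'\tau(x)}$. Since $\Delta|V|\ge-C|V|$ outside a compact subset of $M$ and $\Ric\,g=-g$, the mean value inequality on these balls gives
\begin{equation}\label{growth}
\log(1+|V|^2)\le C_K|\tau|\quad{\rm on}\ K\cap M .
\end{equation}
Put $p=|\nabla^{1,0}V|$, $q=|\dbar V|$, $Q=k+|V|^2$ and $w=k\log(Q/k)$, where $k\ge1$. We have $\Box|V|^2\ge p^2+q^2-|V||\nabla^*\nabla V|$ and $|\partial|V|^2|\le|V|(p+q)$. Therefore
$$
\Box w+|V||\nabla^*\nabla V|\ge\frac{k}{Q^2}\big(k(p^2+q^2)-2|V|^2pq\big)\ge\frac{k^2p^2}{2Q^2}-2q^2 .
$$
Multiply by $\eta_R\zeta_T$ and integrate by parts twice. By (\ref{cut}) and (\ref{growth}), the term $\int w\eta_R\Box\zeta_T$ tends to $0$ as $T\to\infty$. So does the mixed term, since the volume of $\{\tau\le-T\}\cap{\rm supp}\,\eta_R$ decays exponentially by (\ref{int}). The remaining term is at most $CR^{-1}\|V\|^2$, because $0\le w\le|V|^2$. Letting $R\to\infty$ and then $k\to\infty$, we get
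$$
\int p^2\le4\int q^2+2\int|V||\nabla^*\nabla V|<\infty ,
$$
which proves $(*)$.

Now let $f\in C_0^\infty(M)$ be real. We claim that the solution $u\in W^{1,2}(M)$ of $u-\Box u=f$ has its Hessian in $L^2$. The manifold $M'=M\setminus\{h=0\}$ is Stein. Exhaust it by smoothly bounded strongly pseudoconvex domains $M_j$. The minimizer $u_j$ of $\|\dbar u\|^2+\|u-f\|^2$ on $M_j$ satisfies $\dbar u_j\in{\rm Dom}\,\dbar^*$ and $u_j+\dbar^*\dbar u_j=f$. The norms of $u_j$, $\dbar u_j$ and $\dbar^*\dbar u_j$ are at most $\|f\|$. Since $\Ric\,g=-g$ and the boundary term is nonnegative, the Morrey-Kohn-H\"ormander identity gives
$$
\|\nabla^{0,1}\dbar u_j\|^2\le\|\dbar^*\dbar u_j\|^2+\|\dbar u_j\|^2\le2\|f\|^2 .
$$
A weak limit $u'$ solves $u'-\Box u'=f$ on $M'$, and $u'$, $\dbar u'$, $\nabla^{0,1}\dbar u'$ are in $L^2$. A $\dbar$-equation with $L^2$ data extends across an analytic set \cite[VIII.7.3]{De}, so $u'\in W^{1,2}_{\rm loc}(M)$. As $\{h=0\}$ has zero capacity in $M$, the equation $u'-\Box u'=f$ holds on $M$ and $u'$ is smooth there. By $(*)$ we have $u'\in W^{1,2}(M)$, hence $u'=u$.

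Let $V$ be the $(1,0)$ part of the gradient of $u$. Then $|\dbar V|=|\nabla^{0,1}\dbar u|\in L^2$, and $|\nabla^*\nabla V|\le C|V|$ outside the support of $f$ by Bochner's formula. A second application of $(*)$ proves the claim.

For such $u$, Bochner's formula now shows that $\Delta|\nabla u|^2\in L^1(M)$. The functions $w_k=k|\nabla u|^2/(k+|\nabla u|^2)$ lie in $W^{1,2}(M)$, and $\Delta w_k\to\Delta|\nabla u|^2$ in $L^1$ by dominated convergence. Approximating $\psi$ in $W^{1,2}$ by uniformly bounded test functions, we get $\int w_k\Delta\psi=\int\psi\Delta w_k$. As $k\to\infty$, (\ref{BE}) follows from the pointwise Bochner inequality. For a general $u$ in (\ref{BE}), approximate $u-\Box u$ in $W^{1,2}$ by test functions $f$. The corresponding solutions and their Laplacians converge in $W^{1,2}$, so (\ref{BE}) persists.

Finally, the Bishop-Gromov inequality gives $\vol\,B(x,r)\ge cr^{2n}$ for $r\le1$, locally uniformly in $x\in\overline M$. So the null set $\overline M\setminus M$ is also ${\cal H}^{2n}$-null. \qed

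\medskip

We can now use the standard estimates on ${\rm RCD}(-1,2n)$ spaces, whose constants on balls of bounded radius depend only on $n$. These are volume doubling and the Poincar\'e inequality \cite{Ra}, hence Moser's mean value and Harnack inequalities, and the gradient estimate \cite{Ji}
\begin{equation}\label{grad}
\sup_{B(x,r)}|\nabla w|\le C\Big(r^{-1}\sup_{B(x,2r)}|w|+r\sup_{B(x,2r)}|\Delta w|\Big),\qquad r\le1 .
\end{equation}
They apply to smooth solutions and subsolutions on $M$ which are bounded on bounded sets. Indeed, (\ref{cut}) and Caccioppoli's inequality show that these are in $W^{1,2}_{\rm loc}(\overline M)$ and are weak solutions or subsolutions on $\overline M$.

For $f\in{\cal O}(P)$ and $k\ge1$ write $|f|_k=|f|e^{-k\varphi/2}$ and $\|f\|_k^2=\int_{P_\reg}|f|_k^2\,g^n$. From now on constants do not depend on $P$.

\medskip

\textbf{Lemma 4.} {\it We have $g_P\ge c\,\omega_0$, and each set $\{\varphi_P\le L\}$ is relatively compact in $P$. For every $L$ there is $C_L$ such that the following holds whenever $x\in P_\reg$ and $\varphi_P(x)\le L$.

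{\rm(a)} $|\varphi|+|\nabla\varphi|\le C_L$ on $B(x,5)$, and $\vol\,B(x,r)\ge r^{2n}/C_L$ for $r\le1$.

{\rm(b)} There is a point $o$ with $\tau(o)\ge-C_L$ such that the $\omega$-ball with center $o$ and radius $1/C_L$ lies in $P_\reg\cap B(x,2)$.

{\rm(c)} For $f\in{\cal O}(P)$ and $k\ge1$,}
$$
|f|_k^2(x)+k^{-1}\big|\nabla|f|_k\big|^2(x)\le C_Lk^n\int_{B(x,1/\sqrt k)}|f|_k^2\,g^n .
$$

{\it Proof.} Applying (\ref{grad}) to the coordinates $z_a$ gives $g\ge c\,\omega_0$. Since $\varphi+C_0\ge0$ and $\Delta\varphi=2n$, Harnack's inequality and (\ref{grad}) give the first half of (a).

By (\ref{v}) and the inequality of arithmetic and geometric means, $\Box v\ge c_Le^{-\alpha\tau/n}$ on $B(x,5)$. On the other hand $v$ is bounded and subharmonic, and $\int\chi^2e^v\Delta v\le\int e^v|\nabla\chi|^2$ for every Lipschitz cut-off function $\chi$. By doubling, the mean of $\Box v$ over $B(x,1)$ is bounded. So some $o\in B(x,1)\cap M$ has $\tau(o)\ge-C_L'$.

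On $B(x,5)\cap\{\tau\ge-C_L'-1\}$ the metric $g$ is uniformly equivalent to $\omega$, because it is bounded below and has bounded determinant. Hence a path from $o$ of small $\omega$-length cannot leave $B(o,1)$, which lies over a compact subset of $P$. This proves (b). It also bounds $\vol\,B(x,2)$ from below, and the rest of (a) follows from the Bishop-Gromov inequality. The points $o$ as in (b) form a relatively compact subset of $P$, and $\rho$ is Lipschitz, so $\rho$ is bounded on $\{\varphi\le L\}$.

For (c) use the metric $kg$, and view $f$ as a section $s$ of the trivial bundle with metric $e^{-k\varphi}$, whose curvature is $kg$. Then $\Box|s|^2=|\nabla s|^2-n|s|^2$ and $\Box|\nabla s|^2\ge-C_n|\nabla s|^2$ (cf. \cite[Proposition 2.1]{DS}). Both $|s|$ and $|\nabla s|$ are bounded on bounded sets, by (\ref{grad}) applied to $f$ and $\varphi$. So (c) follows from the inequalities of Caccioppoli and Moser, together with (a). \qed

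\medskip

\textbf{Lemma 5.} {\it Given $L$ and $k_0$, there is $k_1$ with the following property. For every ball section $P$ and every $y\in P_\reg$ with $\varphi_P(y)\le L$, there are an integer $k\in[k_0,k_1]$ and $f\in{\cal O}(P)$ such that $|f|_k(y)\ge1$ and $\|f\|_k\le1$.}

\medskip

{\it Proof.} Otherwise there are pairs $(P_j,y_j)$ for which no $k\in[k_0,j]$ works. Let $M_j$ be the component of $(P_j)_\reg$ containing $y_j$. We use the following results of De Philippis-Gigli \cite{DPG}. Pointed noncollapsed ${\rm RCD}(-1,2n)$ spaces whose unit balls have volume bounded below form a compact class, with convergence of the measures. Their tangent cones are metric cones. The cross-section of such a cone is a compact RCD space \cite{Ke}, so its Laplacian has discrete spectrum.

We may thus assume that $(\overline M_j,y_j)\to(Z,y)$, and by (\ref{grad}) that $h$ converges to a function on $Z$. Let $N(r)$ be the supremum of its modulus on $B(y,r)$. By (\ref{int}) and Lemma 4(a), $N(r)\ge cr^{2n/b}$ for $r\le1$. Fix $A>2n/b$, and let $r_i$ maximize $N(r)r^{-A}$ on $[1/i,1]$. Then $r_i\to0$ and $N(tr_i)\le t^AN(r_i)$ for $1\le t\le1/r_i$. By (\ref{grad}), a subsequence of $h/N(r_i)$ converges at the scales $r_i$ to a function $H\not\equiv0$ on a tangent cone ${\cal C}$ of $Z$ at $y$.

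Locally uniform limits of harmonic functions are harmonic \cite{AH}. So $H$ expands by separation of variables into homogeneous terms. Blowing up once more at the vertex replaces $H$ by its lowest term. By a diagonal argument we find integers $K_i\to\infty$, indices $j_i\ge iK_i$, and constant multiples $H_i$ of $h$ such that
$$
(\overline M_{j_i},K_ig_{P_{j_i}},y_{j_i})\to{\cal C},\qquad H_i\to H\not\equiv0,
$$
where $H$ is now homogeneous. Below, $g$ and $\varphi$ refer to $P_{j_i}$, and $r$ is the distance to the vertex of ${\cal C}$.

Near a point where $H\ne0$, the approximating spaces are smooth noncollapsed K\"ahler-Einstein manifolds. By the theorems of Anderson \cite{An} and Cheeger-Naber \cite{CN}, the points of $\{H\neq0\}$ with Euclidean tangent cone form an open set on which the convergence is smooth, and the remaining points form a set of Hausdorff dimension at most $2n-4$. Let ${\cal C}^\circ$ be this open set, with the vertex removed. It is invariant under dilations. After passing to a subsequence the complex structures converge too. So ${\cal C}^\circ$ is K\"ahler, and its K\"ahler form is $dd^c(r^2/2)$, because the Hessian of $r^2/2$ is the metric.

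We claim that for every $\epsilon>0$ there is $\chi\in C_0^\infty({\cal C}^\circ)$ with $0\le\chi\le1$ and
\begin{equation}\label{chi}
\int_{\cal C}\big(|\nabla\chi|^2+(1-\chi)^2\big)e^{-r^2/2}\le\epsilon^2 .
\end{equation}
Given $R\ge2$, choose $A_R$ so that $p=A_R-\log(|H_i|^2+\delta)\ge1$ on the ball of radius $4R$, for all large $i$ and $0<\delta\le1$. Since $p$ is superharmonic, $\int\eta^2|\nabla\log p|^2\le4\int|\nabla\eta|^2$ for cut-off functions $\eta$. Moreover $\log p$ is uniformly bounded on a ball of definite volume, as $H\not\equiv0$. By Poincar\'e's inequality, $\log p$ is uniformly bounded in $W^{1,2}$ on the ball of radius $R$. Let $i\to\infty$ and then $\delta\to0$. We find that $\{H=0\}$ has measure zero and that $w=\log(A_R-\log|H|^2)$ has finite energy on ${\cal C}^\circ\cap\{r<R\}$. So for large $T$ the function $(1-w/T)_+$ cuts off $\{H=0\}$ with small energy. What remains of $\{r\le R\}\setminus{\cal C}^\circ$ in its support is a compact ${\cal H}^{2n-2}$-null set. Cover this set by finitely many balls with radii $t_a$ such that $\sum t_a^{2n-2}$ is small. Since balls of radius $t$ have volume at most $Ct^{2n}$, it too can be cut off with small energy. A radial cut-off at large $R$ and a smoothing give (\ref{chi}).

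Fix a small $\epsilon$, to be specified, and such a $\chi$. Choose a compact smoothly bounded domain $\Sigma\subset{\cal C}^\circ\cap\{r=1\}$ and $0<r'<r''$ such that ${\rm supp}\,\chi$ lies in the interior of $\Sigma\times[r',r'']$. Choose closed $1$-forms $\xi_1,\dots,\xi_d$ on $\Sigma$ representing a basis of $H^1(\Sigma,2\pi{\mathbb Z})$, and pull them back to the cone over $\Sigma$. By Dirichlet's approximation theorem there is an integer $Q$ with the following property. For every $\lambda\in{\mathbb R}^d$ there are integers $t\in[1,Q]$ and $m_1,\dots,m_d$ such that
\begin{equation}\label{dir}
\xi=\sum(t\lambda_a-m_a)\xi_a\quad\mbox{satisfies}\quad|\xi|\le\epsilon\ \ {\rm on}\ {\rm supp}\,\chi .
\end{equation}

Put $W=\Sigma\times[r'/\sqrt Q,r'']$. Using the smooth convergence, identify a neighborhood of $W$ with an open subset of $M_{j_i}$. Let $\alpha_i=K_i\,d^c\varphi$ and $\alpha_\infty=d^c(r^2/2)$, each computed in its own complex structure. Then $d(\alpha_i-\alpha_\infty)\to0$ smoothly. On a compact manifold with boundary, small exact forms have small primitives. So on $W$
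$$
\alpha_i-\alpha_\infty=\sum_a\lambda_{ia}\xi_a+d\psi_i+e_i,\qquad e_i\to0\ {\rm uniformly}.
$$
Apply (\ref{dir}) to $(\lambda_{ia})_a$. We may assume that $t$ does not depend on $i$. The closed form $t(\alpha_i-\alpha_\infty-e_i)-\xi$ has periods in $2\pi{\mathbb Z}$, so it equals $d\vartheta_i$ for a map $\vartheta_i:W\to{\mathbb R}/2\pi{\mathbb Z}$. Put $k=tK_i$, $\chi_t(x)=\chi(\sqrt t\,x)$ and
$$
s=\chi_te^{-tr^2/4},\qquad f_0=s\,e^{\sqrt{-1}\vartheta_i}e^{k\varphi/2}\in C_0^\infty(M_{j_i}).
$$
Then
$$
|\dbar f_0|e^{-k\varphi/2}=\Big|\big(ds-\sqrt{-1}(t\alpha_\infty+\xi+te_i)s\big)^{0,1}\Big| .
$$
In the complex structure of the cone, $(ds-\sqrt{-1}\,t\alpha_\infty s)^{0,1}=e^{-tr^2/4}\dbar\chi_t$. Now measure lengths and volumes by $kg$, and use the weight $e^{-k\varphi}$. Since $\xi$ is invariant under dilations, (\ref{chi}) and (\ref{dir}) give $\|f_0\|\le C_n$ and $\|\dbar f_0\|\le C_n\epsilon$ for large $i$.

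We have $dd^c(k\varphi)+\Ric\,g\ge\frac12kg$. By H\"ormander's estimate on the Stein manifold $M_{j_i}\setminus\{h=0\}$ (cf. \cite[VIII.6]{De}), there is a holomorphic function $f$ there with $\|f-f_0\|\le C_n\epsilon$. It extends across $\{h=0\}$ in $M_{j_i}$ because it is $L^2$, and then across the singular set by normality. We put $f=0$ on the other components.

By Lemma 4(c), $|f|_k$ is Lipschitz on the unit $kg$-ball about $y_{j_i}$, with a constant depending only on $L$. By (\ref{chi}), any limit of these functions on $\{r<1\}\subset{\cal C}$ is within $C_n\epsilon$ of $e^{-r^2/4}$ in $L^2$. In view of the volume bound in Lemma 4(a), we get $|f|_k(y_{j_i})\ge1/2$ for large $i$, provided that $\epsilon$ was chosen small in terms of $L$. Returning to the volume form $g^n$, we have $\|2f\|_k^2\le C_nk^{-n}\le1$. Also $k_0\le k\le QK_i\le j_i$ for large $i$. This is a contradiction. \qed

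\medskip

If $P\subset\subset P'$ are ball sections, then $\varphi_{P'}\le\varphi_P$. Indeed, for $t>0$ the function $\varphi_{P'}-\varphi_P+t\tau$ attains its maximum on $P_\reg$ by Lemma 4. At that point $g_{P'}\le g_P$, so $\varphi_{P'}\le\varphi_P$. Thus the maximum is negative, and we let $t\to0$.

Now let $G\subset U$ be an increasing union of Stein open sets. It is exhausted by ball sections $P_1\subset\subset P_2\subset\subset\cdots$. The functions $\varphi_j=\varphi_{P_j}$ decrease to a psh function $\varphi_G\ge-C_0$ on $G_\reg$. By normality it extends, through upper limits, to a locally bounded psh function on $G$.

\medskip

\textbf{Lemma 6.} {\it $\varphi_G$ is an exhaustion function of $G$.}

\medskip

{\it Proof.} The sets $\{\varphi_G<L_0\}$ are open, so it suffices to consider their regular points. Suppose that $x_j\in G_\reg$ leaves every compact subset of $G$, while $\varphi_G(x_j)<L_0$. Passing to a subsequence of $(P_j)$, we may assume that $x_j\in P_j$ and $\varphi_j(x_j)<L_0$. We may also assume that the points $o_j$ given by Lemma 4(b) converge to a point $o$. For large $j$, the points $o$ and $x_j$ are then joined by a path in $(P_j)_\reg$ on which $\varphi_j\le C_{L_0}$.

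Put $L=C_{L_0}+4$ and $S_j=\{\varphi_j\le L\}\subset(P_j)_\reg$. Let $S_j'$ be the $1$-neighborhood of $S_j$ in $(P_j)_\reg$. On $S_j'$ we have $\varphi_j\le C_L$, so its volume is at most $e^{C_L}\mu(U)$. By Lemma 4(a), for each $r>0$ the sets $S_j$ have $r$-nets of bounded cardinality.

Choose $k_0$ so that $\max(16,C_Lk^n)\le e^k$ for $k\ge k_0$. Apply Lemma 5 at the points of an $r$-net, with $r$ small, and use the gradient bound in Lemma 4(c). After passing to a subsequence, we get finitely many integers $k(a)\ge k_0$, independent of $j$, and functions $f_{j,a}\in{\cal O}(P_j)$ such that
$$
\int_{P_j}|f_{j,a}|^2e^{(1-k(a))\varphi_j}\mu\le1,\qquad\max_a|f_{j,a}|e^{-k(a)\varphi_j/2}\ge\frac12\quad{\rm on}\ S_j .
$$
We may assume that $f_{j,a}\to f_a$ locally uniformly on $G_\reg$, and $f_a\in{\cal O}(G)$ by normality. Since $\varphi_j\ge\varphi_G$, Fatou's lemma gives
$$
\int_{P_j}|f_a|^2e^{(1-k(a))\varphi_j}\mu\le\int_G|f_a|^2e^{(1-k(a))\varphi_G}\mu\le1\qquad\mbox{for all }j .
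$$
By Lemma 4(c), the differences $f_a-f_{j,a}$ are uniformly bounded on $S_j'$. As $\mu(U)<\infty$, dominated convergence gives $\int_{S_j'}|f_a-f_{j,a}|^2\mu\to0$. By Lemma 4(c) again, $\sup_{S_j}|f_a-f_{j,a}|\to0$. Hence the function $\Psi=\max_a k(a)^{-1}\log|f_a|^2$, which does not depend on $j$, satisfies
\begin{equation}\label{Psi}
|\Psi-\varphi_j|\le1\quad{\rm on}\ S_j\qquad\mbox{for all large }j .
\end{equation}

Let $W$ be the component of $\{\Psi<L-2\}$ containing $o$. By (\ref{Psi}), $W$ contains the paths above, so $x_j\in W$ for all large $j$. Now fix one large $j$. The set $W_\reg$ is connected by normality, and it does not meet $\{\varphi_j=L\}$ by (\ref{Psi}). Since $S_j$ is relatively compact in $P_j$, it follows that $W_\reg\subset S_j$. So $W$ is relatively compact in $G$, a contradiction. \qed

\medskip

{\it Proof of the Theorem.} An intersection of two Stein open sets is Stein. So we can cover $X$ by sets $U_a$ as above such that each $\Omega\cap U_a$ is an increasing union of Stein open sets. Let $\varphi_a$ be the exhaustion function of $\Omega\cap U_a$ given by Lemma 6. We claim that $\varphi_a-\varphi_b$ is bounded on $\Omega\cap K$ for every compact $K\subset U_a\cap U_b$.

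Take a smooth function $0\le\chi\le1$ with compact support in $U_a\cap U_b$, equal to $1$ near $K$. Let $P$ belong to the exhaustion of $\Omega\cap U_a$. Choose $P'\supset\overline P\cap{\rm supp}\,\chi$ from the exhaustion of $\Omega\cap U_b$. With $\tau$ and $\omega_0$ taken from $U_a$, and $t>0$, the function
$$
\varphi_{P'}-\varphi_P+2n\log\chi+t\tau
$$
attains its maximum on $P_\reg\cap\{\chi>0\}$, if this set is nonempty. At the maximum point, Lemma 4 gives $g_{P'}\le g_P+C\chi^{-2}\omega_0\le C\chi^{-2}g_P$. The volume forms $\mu$ of the two charts are comparable on ${\rm supp}\,\chi$, so the maximum is bounded independently of $P$, $P'$ and $t$. Letting $t\to0$ we get $\varphi_b\le\varphi_{P'}\le\varphi_P+C$ on $P_\reg\cap\{\chi=1\}$. Now let $P$ increase. The claim follows by symmetry.

It remains to patch, as in \cite{AN}. Choose locally finite open covers $V_a\subset\subset V_a'\subset\subset U_a$ of $X$, repeating charts if necessary. Let $C_{ab}$ bound $|\varphi_a-\varphi_b|$ on $\Omega\cap V_a'\cap V_b'$. Take $p_a\in C_0^\infty(V_a')$ with $p_a\ge0$ such that, on $V_a$, $p_a>C_{ab}$ for each of the finitely many $b$ with $V_a'\cap V_b'\ne\emptyset$. Put
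$$
\psi(x)=\max\{\varphi_a(x)+p_a(x):x\in V_a'\},\qquad x\in\Omega .
$$
Near $\partial V_a'$ the $a$-th term does not realize the maximum. So $\psi$ is locally the maximum of finitely many functions $\varphi_a+p_a$. Let $\varrho$ be a smooth strongly psh exhaustion function of $X$, and let $\gamma$ be convex and increasing sufficiently fast. Then $\psi+\gamma\circ\varrho$ is a real-valued, upper semicontinuous, strongly psh exhaustion function of $\Omega$. A complex space with such a function is Stein \cite[Theorem 6.1]{FN}. \qed

\medskip

{\it Proof of the Corollary.} The first assertion is treated together with the second by taking $B$ to be a point and $W$ to be the union. Contracting the zero section of the negative line bundle $K_S$ gives a normal Stein space $Z$. The total space of $K_S$ carries a nowhere vanishing holomorphic volume form, so $Z\times B$ is log terminal. Let $\Omega\subset Z\times B$ be the ${\mathbb C}^*$-bundle over $W$ obtained by removing the zero section. A principal ${\mathbb C}^*$-bundle is Stein if and only if its base is Stein \cite{MM}. So $\Omega$ satisfies the hypothesis of the Theorem. Therefore $\Omega$ is Stein, and so is $W$. \qed

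\end{document}
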